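\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\Av}{\mathbb E}\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}\newcommand{\cA}{\mathcal A}\newcommand{\cZ}{\mathcal Z}
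\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{len}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{null}\DeclareMathOperator{\val}{val}

\title[Completed Hecke algebras of definite groups]
{On the components of completed Hecke algebras of definite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider the completed Hecke algebra of an arbitrary semisimple group
$G/\Q$ that is compact at infinity. For all but finitely many primes $p$ and
every tame level, we prove that each of its irreducible components has Krull
dimension at least $1+\dim B$, where $B$ is a Borel subgroup. This is the
dimension predicted by Calegari and Emerton. We also prove that, as the weight
grows, all but an arbitrarily small proportion of automorphic forms on $G$ have
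Hecke eigensystems of bounded multiplicity. We use no Galois representations,
no endoscopy and no finiteness hypothesis, so both results hold for $E_8$.
In their place, a transcendence argument shows that on every component the
infinitesimal character depends on the Hecke eigenvalues.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Historical background}

The infinite fern of Gouv\^ea and Mazur \cite{GM98} shows that the Hecke
algebra of $p$-adic modular forms has dimension at least four. Bella\"iche and
Khare \cite{BK15} used it to bound from below each local factor of the mod $p$
Hecke algebra. For small primes, Medvedovsky \cite{Me18} reached the same bound
by counting forms of small nilpotence order. Truong \cite{Tr26} carried her
method to projective augmented modules for $\mathrm{GL}_2(\Q_p)$. That argument
needs neither Galois representations nor $q$-expansions, but it assumes that
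the residual Hecke eigenspace has finite length.

For a group that is compact at infinity, Calegari and Emerton predict that the
completed Hecke algebra has dimension $1+\dim B$ \cite{CE12,Em14}. Results in
higher rank come from the infinite fern for unitary groups \cite{Ch11,HS22} and
from patching \cite{GN22}. Both methods begin with Galois representations,
which are not available for a group of type $E_8$.

A related problem is to bound the multiplicity of a Hecke eigensystem. For
classical groups one has the endoscopic classification \cite{Ar13}. For a
general group, it is not even known that the Hecke eigenvalues of a form
determine its weight. We treat the two problems together.

\subsection{The completed Hecke algebra}

Let $G\ne1$ be a connected semisimple group over $\Q$ with $G(\R)$ compact.
This includes restrictions of scalars from totally real fields. Let $b$ be the
dimension of a Borel subgroup of $G_{\overline\Q}$.

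Fix a level $U=\prod_qU_q$ and a finite set $\mathcal R$ of primes outside
which $U_q$ is hyperspecial. Let $\cH$ be the ring of integral spherical Hecke
operators away from $\mathcal R$. For a dominant weight $\lambda$, it acts on
\[
S_\lambda=\{\phi:G(\A_f)/U\to V_\lambda\ :\
\phi(\gamma g)=\gamma\phi(g)\text{ for }\gamma\in G(\Q)\}.
\]
For $p\in\mathcal R$, it also acts on the completed homology
\[
\widetilde H=\Z_p[[G(\Q)\backslash G(\A_f)/U^p]].
\]
The \emph{completed Hecke algebra} $\T$ is the closure of the image of
$\Z_p\otimes\cH$. It is a finite product of local rings $A_\m$, indexed by the
residual eigensystems. We do not assume that it is noetherian.

\subsection{Main results}

We first give the dimension bound.

\begin{theorem}\label{thm:A}
Let $p$ lie outside a finite set of primes depending only on $G$. For every
tame level and every minimal prime $\mathfrak p$ of $\T$,
\[
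\dim\T/\mathfrak p\ge1+b.
\]
\end{theorem}

\begin{corollary}\label{cor:A}
For these $p$, every $A_\m$ has dimension at least $1+b$. If its maximal ideal
$\n$ satisfies $\dim\n/(p,\n^2)\le b$, then
$A_\m\simeq W(A_\m/\n)[[X_1,\dots,X_b]]$.
\end{corollary}

Our second theorem concerns classical forms. Let $|\lambda|$ be the largest
pairing of $\lambda$ with a simple coroot. For an eigensystem $c$ of $\cH$, put
\[
m_k(c)=\sum_{|\lambda|\le k}\dim S_\lambda[c].
\]
The sum of $m_k(c)$ over all $c$ has order $k^b$.

\begin{theorem}\label{thm:B}
For every $G$, $U$ and $\mathcal R$, there is a constant $C$ such that, for all
$k,M\ge1$,
\[
\sum_{c:\ m_k(c)\ge M}m_k(c)\le C\,M^{-1/(2b)}\,k^b .
\]
\end{theorem}

Thus multiplicity one and strong multiplicity one hold up to a bounded
ambiguity, outside a set of forms of arbitrarily small density. For a definite
group of type $E_8$ over $\Q$, we have $b=128$. We do not prove noetherianness
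or the upper bound for the dimension, and Theorem \ref{thm:A} omits finitely
many primes.

Both theorems follow from a statement about valuations. After passing to a
completed skew field of fractions of the Iwasawa algebra, $\widetilde H$ splits
into finitely many blocks. Each block defines a discrete valuation on $\T$. We
show that its residue field has transcendence degree at least $b$. In Section
\ref{sec:val} we prove this when the infinitesimal character does not increase
the transcendence degree. Infinitesimal characters were used to bound
Gelfand--Kirillov dimensions in \cite{DPS23}, and the use of Casimir symbols at
critical radii is due to Sorgdrager \cite{So26} for $\mathrm{GL}_2$.

It remains to exclude an infinitesimal character that is independent of the
Hecke eigenvalues. The weight bounds the $\ell$-adic size of $T_\ell$
\cite{La11}. In Section \ref{sec:aux} we show that, for large $\ell$, this
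bound is nearly attained in a suitable sense. This was suggested by
Gouv\^ea's observation that slopes in weight $k$ rarely exceed $k/(\ell+1)$
\cite{Go01}. Hence the operators $T_\ell$ detect the weight.

The main difficulty is to apply this to a single $p$-adic block, which has no
$\ell$-adic meaning. In Section \ref{sec:trans}, we use Siegel's lemma to
enclose the block in the kernel of an integral Hecke operator. At most scales,
this kernel is $\ell$-adically separated from the image, for most $\ell$. The
product formula then gives a contradiction. The use of auxiliary functions is
modelled on the study of algebraic values of Hecke characters \cite{Wa81}.

\subsection{Notation and conventions}

Fix a Galois number field $E$ splitting $G$, a Borel pair $(B,T)$ with root
coordinates, and an integral model $\cG$ away from finitely many primes. We
call $q\ge5$ \emph{good} if it is unramified in $E$ and these data have good
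reduction at $q$. For such $q$, fix $E\to\overline\Q_q$ and put
$K_q=\ker(\cG(\Z_q)\to\cG(\F_q))$. Throughout, $p$ is good and is large enough
for Lemma \ref{lem:pencil}. We write $\nu$ for the number of positive roots.

The letter $C$ denotes positive constants, which may change from line to line.
They never depend on the weight or on the auxiliary prime $\ell$. We omit
integer parts. For a semisimple operator $v$, let $\det'v$ be the product of
its nonzero eigenvalues. If $v$ preserves a lattice over a discrete valuation
ring, then
\begin{equation}\label{eq:det}
\text{the product of the nonzero elementary divisors of $v$ divides }
\det{}'v,
\end{equation}
since $\det'v$ is a sum of minors of size $\rk v$.

\section{Automorphic forms and Iwasawa matrices}\label{sec:setup}

We bound the heights of Hecke operators and compare two norms on polynomial
functions. We then compute the rank of a Hecke operator on classical forms
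from its matrix over an Iwasawa algebra.

\subsection{Integral Hecke operators}

Hecke operators on $G$ have denominators that grow with the weight. We absorb
them in an extra weight variable. In Sections \ref{sec:setup}--\ref{sec:trans}
we work with
\[
\bG=G\times\mathbb G_m,\qquad d=\dim\bG,\qquad d-\nu=b+1,
\]
and $T,\cG,K_q,\cH,\T,S_\lambda$ refer to $\bG$. We take $U_p=K_p$, and level
$\Z_q^\times$ on the second factor for $q\ne p$. The \emph{coordinates} of a
weight $\lambda=(\lambda_0,n)$ are $n$ and the pairings of $\lambda_0$ with the
simple coroots. Let $|\lambda|$ be their largest absolute value, and let
$\cB(k)$ be the set of weights with all coordinates in $[k,2k]$.

Write $\bG(\A_f)=\bigsqcup_{i=1}^h\bG(\Q)a_iU$. The stabilizers are trivial,
since $K_p$ is torsion-free. We have a ring homomorphism
\begin{equation}\label{eq:matrix}
\cH\longrightarrow M_h(\Z[\bG(\Q)]),\qquad
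v\longmapsto\Bigl(\sum_\gamma v(a_i^{-1}\gamma a_j)\,\gamma\Bigr)_{i,j},
\end{equation}
which gives the action on $S_\lambda=V_\lambda^h$. Let $\cP_\lambda$ be the
space of $h$-tuples of functions in the span of the matrix coefficients
$x\mapsto\langle e',x^{-1}e''\rangle$ of $V_\lambda$. The matrices
\eqref{eq:matrix} act on it by left translation, and
$\cP_\lambda\simeq S_\lambda^{\dim V_\lambda}$. Put
\[
\cP(k)=\bigoplus_{\lambda\in\cB(k)}\cP_\lambda,\qquad\dim\cP(k)\asymp k^d.
\]
Let $\psi_\lambda(x)=\langle e^*,xe\rangle$ be the highest weight matrix
coefficient, so that $\psi_\lambda(n^-tn)=\lambda(t)$ on the big cell $N^-TN$.

\begin{definition}
A good prime $\ell\notin\mathcal R$ is \emph{auxiliary} if it splits completely
in $E$, if $U_\ell=\cG(\Z_\ell)$, and if every $a_{i,\ell}$ is $1$. A
cocharacter $\mu$ is \emph{admissible} if it is strictly dominant and
$\xi(\lambda):=\langle\lambda,\mu\rangle\le0$ on every $\cB(k)$.
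\end{definition}

We choose the $a_i$ so that almost all split primes are auxiliary. The
admissible cocharacters include all those in a nonempty open cone. Fix one, and
put
\[
\tau_\ell=\mu(\ell)^{-1},\qquad T_\ell=1_{U_\ell\tau_\ell U_\ell}.
\]
A \emph{monomial} is a product $T_m=\prod_{\ell\mid m}T_\ell$, where $m$ is a
squarefree product of auxiliary primes. An operator has \emph{size} $(L,H)$ if
it is $\sum_{m\le L}c_mT_m$ with integers $|c_m|\le e^H$. We always take
$L\ge2$.

\begin{lemma}\label{lem:height}
Let $v$ have size $(L,H)$, and let $\lambda\in\cB(k)$.
\begin{enumerate}
\item
The ring $\cH$ acts semisimply on $S_\lambda$. The eigenvalues of $v$ are
algebraic integers whose conjugates have absolute value at most $e^HL^{Ck}$.
\item
The same holds for $v$ after replacing $U_\ell$ by $K_\ell$, if the auxiliary
prime $\ell$ does not occur in $v$.
\item
The eigenvalues of $\ell^{\xi(\lambda)}T_\ell$ on
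$S_\lambda\otimes_E\overline\Q_\ell$ are integral.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\ell^{\xi(\lambda)}\tau_\ell$ preserves the Weyl lattice of
$V_\lambda$, which gives (3). Since $\xi\le0$ on the Galois-stable set
$\cB(k)$, each monomial preserves a lattice at every finite place of $E$. After
a twist by a power of the adelic norm on $\mathbb G_m$, the space $S_\lambda$
is unitary. Hence the adjoint $T_m^*$ is a rational multiple of a Hecke
operator, all Hecke operators are normal, and $\|T_m\|\le m^{Ck}$. This proves
(1) and (2).
\end{proof}

\subsection{Norms of polynomial functions}

Let $f$ be a sum of matrix coefficients of weights $|\lambda|\le2k$, or of
their duals. On the big cell, $f$ is a Laurent polynomial of degree at most
$Ck$. For good $q$, let $|f|_q$ be its largest coefficient. This is the norm
defined by the coordinate ring of $\cG$. It is invariant under translation by
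$\cG(\Z_q)$, and $g-1$ has operator norm at most $q^{-1}$ for $g\in K_q$.

\begin{lemma}\label{lem:norms}
With a constant $C$ independent of the prime, we have
\[
|f|_q\le q^{Ck}\sup_{K_q}|f|\quad(q\text{ good}),\qquad
|f|_\ell\le\ell^{Ck/\ell}\sup_{U_\ell}|f|\quad(\ell\text{ auxiliary}).
\]
\end{lemma}

\begin{proof}
By Newton interpolation, a polynomial of degree $n$ with a unit coefficient has
supremum at least $q^{-n/(q-1)}$ on $\Z_q^d$, and at least $q^{-Cn/q}$ on
$(\Z_q^\times)^d$. The latter bound gives the second inequality.

For the first, suppose $|f|_q=1$. The reduction of $f$ vanishes at the identity
to order at most $C_0k$. In formal coordinates, $f$ is therefore given on $K_q$
by $\sum c_\alpha(qt)^\alpha$, $t\in\Z_q^d$, where the $c_\alpha$ are integral
and one with $|\alpha|\le C_0k$ is a unit. The truncation in degree $4C_0k$ has
supremum at least $q^{-2C_0k}$, and the remainder is smaller.
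\end{proof}

For auxiliary $\ell$, we view $\cP(k)\otimes_E\Q_\ell$ as a space of functions
on
\[
X_\ell=\bG(\Q)\backslash\bG(\A_f)/U^\ell=\bigsqcup_ia_iU_\ell.
\]
Let $\Gamma_\ell^\circ(k)$ be its unit ball for the supremum norm. Let
$\Gamma_\ell(k)$ be the $\Z_\ell$-span of the two-sided $U_\ell$-translates of
the functions $\psi_\lambda(x^{-1})$, $\lambda\in\cB(k)$, placed in any of the
$h$ coordinates.

\begin{lemma}\label{lem:translates}
There is a positive integer $\Delta\le\exp(Ck^{d+1}\log k)$ such that, for all
auxiliary $\ell$,
\[
\len\bigl(\Gamma^\circ_\ell(k)/\Gamma_\ell(k)\bigr)
\le\val_\ell\Delta+Ck^{d+1}/\ell.
\]
\end{lemma}

\begin{proof}
The functions $\psi_\lambda(nx^{-1}n^-)$ span $\cP(k)$ when the root
coordinates of $n\in N$ and $n^-\in N^-$ are integers in $[0,Ck]$. Each
$\psi_\lambda$ is a product of at most $Ck$ functions from a fixed finite list.
The Laurent coefficients of these translates therefore have denominators at
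most $C^k$ and conjugates at most $k^{Ck}$. Choose a basis among the
translates, clear denominators, and let $\Delta$ be the absolute norm of a
nonzero maximal minor of the coefficient matrix. Then $\val_\ell\Delta$ bounds
the colength of $\Gamma_\ell(k)$ in the unit ball of $|\cdot|_\ell$. Now apply
Lemma \ref{lem:norms}.
\end{proof}

\subsection{Matrices over the Iwasawa algebra}\label{sec:iwasawa}

Let $q$ be good. Put $\pi=\sqrt q$, let $\cO$ be the ring of integers of
$E_q(\pi)$, with residue field $\F$, and let $\Lambda=\cO[[K_q]]$ have maximal
ideal $\m$. The $\m$-adic graded ring of $\Lambda$ is a polynomial ring in
$d+1$ variables \cite[Theorem 4.5]{ST03}. Thus the $\m$-adic order is a
valuation. Let $D$ be the skew field of fractions of $\Lambda$, and let $Q$ be
its completion. The valuation ring $Q^\circ$ has uniformizer $\pi$ and residue
field $\F(x_1,\dots,x_d)$.

Let $A$ be a matrix over $\Lambda$ with $r$ rows. Its cokernel over $Q^\circ$
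is $\bigoplus_{i=1}^rQ^\circ/\pi^{o_i}$, with $0\le o_i\le\infty$. We call the
$o_i$ the \emph{exponents} of $A$ and put
\[
j_A(n)=\#\{i:o_i\ge n\}.
\]
For a left $\Lambda$-module $P$ of finite length, let $\kappa_A(P)$ be the
length of the cokernel of $A$ with coefficients in $P$. The next lemma is a
uniform version of the rank estimates in \cite{Ha79,Fu24}.

\begin{lemma}\label{lem:length}
Let $1\le m\le n$, and let $P$ be a quotient of $\Lambda/\m^n$. Then
\begin{align}
\kappa_A(P)&\le j_A(m)\len P+Crmn^d,\label{eq:upper}\\
\kappa_A(P)&\ge j_A(n)\len P-C\bigl(j_A(m)-j_A(n)\bigr)n^{d+1}-Crmn^d.
\label{eq:lower}
\end{align}
\end{lemma}

\begin{proof}
Gaussian elimination, always with a pivot of least order, gives a square
submatrix $A_0$ of size $r-j_A(m)$ whose exponents are less than $m$. Its
kernel on $\Lambda/\m^n$ consists of vectors with entries in $\m^{n-m}$, so it
has length at most $Crmn^d$. The kernel and cokernel of $A_0$ on a module of
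finite length have equal length. Hence $\kappa_{A_0}(P)\le Crmn^d$ for every
submodule or quotient $P$ of $\Lambda/\m^n$. This proves \eqref{eq:upper} in
both cases.

Modulo $\pi^n$, the columns of $A$ lie in a direct summand of $(Q^\circ)^r$ of
rank $r-j_A(n)$. Choose $j_A(n)$ standard basis vectors spanning a complement.
They generate a free $\Lambda/\m^n$-submodule of the cokernel of $A$ modulo
$\m^n$. Thus
\begin{equation}\label{eq:free}
\kappa_A(\Lambda/\m^n)\ge j_A(n)\len(\Lambda/\m^n).
\end{equation}
If $P'$ is the kernel of $\Lambda/\m^n\to P$, then
$\kappa_A(\Lambda/\m^n)\le\kappa_A(P')+\kappa_A(P)$. Applying \eqref{eq:upper}
to $P'$ gives \eqref{eq:lower}.
\end{proof}

Let $\cW(k)$ be the image of $\Lambda$ in
$\bigoplus_{\lambda\in\cB(k)}\End V_\lambda$. It is dual to the lattice of
matrix coefficients that are integral on $K_q$. Lemma \ref{lem:norms} gives
\begin{equation}\label{eq:W}
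\m^n\cW(k)\subseteq\pi^{n-Ck}\cW(k).
\end{equation}
Write $\nul_k(A)$ for the corank of $A$ on $\cW(k)$, divided by $\rk\cW(k)$.

Conjugating \eqref{eq:matrix} by the $a_{i,p}$ attaches to $v\in\cH$ a matrix
of size $r=h$ over $\Z[K_p]$. If an auxiliary prime $\ell$ does not occur in
$v$, then \eqref{eq:matrix} has entries in $\Z[U_\ell]$. It defines a matrix of
size $r=h\,|\cG(\F_\ell)|$ over $\Z[K_\ell]$. We call these the \emph{matrices
of $v$ at $p$ and at $\ell$}. They give the action of $v$ on forms of level
$K_p$ and $K_\ell$, respectively.

\begin{proposition}\label{prop:null}
Let $v$ have size $(L,H)$, and let $q$ be $p$ or an auxiliary prime not
occurring in $v$. Let $A$ be the matrix of $v^i$ at $q$, where $1\le i\le h+1$.
For large $k$ and $1\le m\le k\le n$,
\[
|\nul_k(A)-j_A(m)|\le Cr\,\frac{k\log L+H}{n\log q}
+C\Bigl(\frac nk\Bigr)^d\Bigl(j_A(m)-j_A(Cn)+\frac{rm}n\Bigr).
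\]
\end{proposition}

\begin{proof}
By \eqref{eq:W}, the module $P=\cW(k)/\pi^n$ is a quotient of
$\Lambda/\m^{Cn}$. Lemma \ref{lem:length} bounds
$|\kappa_A(P)/\len P-j_A(m)|$ by the second term. By \eqref{eq:det}, the
difference $\kappa_A(P)-\nul_k(A)\len P$ lies between $0$ and the valuation of
$\det'A$. This determinant is a nonzero integer of $E$. Bounding its norm by
Lemma \ref{lem:height} gives the first term.
\end{proof}

\section{Valuations on the Hecke algebra}\label{sec:val}

In this section $q=p$. We construct the valuations, and we bound the
transcendence degree of their residue fields under a hypothesis on the
infinitesimal character.

\subsection{The blocks}\label{sec:blocks}

Choose a basis $X_1,\dots,X_d$ of $p\,\mathrm{Lie}\,\cG_{\Z_p}$, and put
$\beta_i=\exp(X_i)-1$. Let $F\supseteq\cO$ be a complete discretely valued
field, and let $\rho\in p^\Q$ satisfy $1/p<\rho<1$. The ring $\cD_{\rho,F}$
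consists of series $\sum c_\alpha\beta^\alpha$ over $F$ with
$|c_\alpha|\rho^{|\alpha|}\to0$. Its Gauss norm $\|\cdot\|_\rho$ is
multiplicative, and its graded ring is a polynomial ring over $\gr F$ in the
symbols $x_i$ of the $\beta_i$ \cite[Theorem 4.5]{ST03}.

This ring contains $X_i=\log(1+\beta_i)$. The centre $\cZ$ of the enveloping
algebra is central in it. For $F=\cO[1/p]$ and $\rho_0=p^{-1/2}$, it is a
subring of $Q$. Let $\cA\subseteq M_h(Q)$ be the commutative algebra generated
by $\cO[1/p]$, $\T$ and $\cZ$.

\begin{lemma}\label{lem:blocks}
There are an $\cA$-stable decomposition $Q^h=\bigoplus_wQ_w$ and discrete
multiplicative seminorms $|\cdot|_w$ on $\cA$ with the following properties for
$a\in\cA$ and $x\in Q_w$.
\begin{enumerate}
\item
If $\|a\|\le1$, then $\|a^hx\|\le|a|_w\|x\|$ and $\|ax\|\ge|a|_w^h\|x\|$.
\item
If $|a|_w\ne0$, then $\|a^nx\|\asymp|a|_w^n\|x\|$, uniformly in $n\in\Z$ and $x$.
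\end{enumerate}
\end{lemma}

\begin{proof}
By Hensel's lemma \cite[Theorem 2.2.2]{Ke10}, a polynomial over $Q$ factors
according to the slopes of its Newton polygon, in any prescribed order. Hence
an endomorphism $a$ splits $Q^h$ into a direct sum of subspaces indexed by
numbers $\sigma\ge0$. Every nonzero $x$ in the summand indexed by $\sigma$
satisfies
\[
a^nx=\sum_{i<n}a^ix\,c_i,\qquad
n\le h,\quad|c_i|\le\sigma^{n-i},\quad|c_0|=\sigma^n.
\]
This relation gives (1) and (2), with $\sigma$ in place of $|a|_w$, and shows
that $\sigma^{h!}\in|Q|$. The decomposition is canonical, so it is preserved by
$\cA$. Refine it until each $a$ has a single value $\sigma=|a|_w$ on each
summand. The spectral radius is ultrametric and submultiplicative on commuting
operators. By (2), it is multiplicative.
\end{proof}

We call the $Q_w$ the \emph{blocks}. Fix one. Let $y:\cA\to L^+$ be the map to
the completed residue field of $|\cdot|_w$, and let $L_w\subseteq L^+$ be the
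closed subfield generated by $\cO$ and $y(\cH)$. Write $s(w)\le s^+(w)$ for the
transcendence degrees over $\F$ of the residue fields of $L_w$ and $L^+$.

\subsection{Nilpotent pencils}

Let $\g$ be the Lie algebra of $\cG$. Fix homogeneous generators $P_i$ of the
invariant polynomials on $\g^*_\Q$. For large $p$, they and their
symmetrizations are $p$-integral. We write $x^{(p)}$ for the coordinatewise
$p$th power of $x$.

\begin{lemma}\label{lem:pencil}
For all but finitely many $p$, the following holds over an algebraically closed
field of characteristic $p$. If $Z\subseteq\g^*$ is irreducible and
$P_i(x+tx^{(p)})=0$ for all $x\in Z$, all $t$ and all $i$, then $\dim Z\le\nu$.
\end{lemma}

\begin{proof}
The central coordinate vanishes on $Z$, so we may replace $\bG$ by $G$. Let
$\rk x$ be the rank of $X\mapsto X\cdot x$ on $\g$. Consider the part
\[
Y_e=\{(x,x'):P_i(sx+tx')=0\text{ for all }s,t,i,\ \ \rk x=\rk x'=e\}
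\]
of the nilpotent bicone of \cite{CM09}. We claim that $\dim Y_e\le\nu+e$ in
characteristic zero, and hence in all large characteristics. We adapt the
isotropy argument of \cite{Gi01}.

Let $Y$ be a smooth open subset of a component of $Y_e$, on which $x$, $x'$ and
$x+x'$ lie in fixed nilpotent orbits $O_1,O_2,O_3$. The Jacobson--Morozov
parabolic of the generic element $sx+tx'$ defines a rational map
$Y\times\mathbb P^1\dashrightarrow G/P$. Its indeterminacy locus has
codimension at least two, so we may remove it by shrinking $Y$. For
$(s,t)\ne0$, we obtain a map $Y\to T^*(G/P)$ with moment map $sx+tx'$. The
pullback $\theta_{s,t}$ of the Liouville form is regular and homogeneous of
degree one in $(s,t)$. It is therefore linear, and
$\theta_{1,1}=\theta_{1,0}+\theta_{0,1}$.

If a map to $T^*(G/P)$ has moment map in one orbit $O$, then the pullbacks of
the canonical symplectic form and of the Kirillov--Kostant form $\omega_O$
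agree. Indeed, $O$ has an equivariant lift to some $T^*(G/P')$, and
$T^*(G/P)\times_{\g^*}T^*(G/P')$ is a finite union of conormal bundles
\cite[\S3.3]{CG97}. Thus $Y$ is isotropic in $O_1\times O_2\times O_3$ for
$\omega_{O_1}+\omega_{O_2}-\omega_{O_3}$. Since $\dim O_3\le2\nu$, the claim
follows.

Now let $e$ be the generic rank on $Z$. The map
$(g,x)\mapsto(gx,gx^{(p)})$ sends a dense open subset of $G\times Z$ to $Y_e$.
Frobenius has zero differential. At $(1,x)$, the image of the differential
therefore contains $T_xZ\oplus0$, and it projects onto $\g\cdot x^{(p)}$. Hence
$\dim Z+e\le\nu+e$.
\end{proof}

\subsection{The transcendence degree}

\begin{proposition}\label{prop:degree}
If $s^+(w)=s(w)$, then $s(w)\ge d-\nu$.
\end{proposition}

\begin{proof}
Put $s=s(w)$. We may assume $s<d$. Given a finitely generated module over
$\cO_F[[K_p]][1/p]$, choose a lattice, reduce it modulo a uniformizer, and pass
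to the graded module. Its support is a cone in $\g^*$. The dimension and
multiplicity of this graded module do not depend on the lattice, and the
multiplicity is additive. Let $Z$ be the cone attached to
\[
M=\cO_{L^+}[[K_p]][1/p]^h\big/\bigl(v-y(v):v\in\cH\bigr)
\]
and the lattice generated by the standard basis.

\emph{Step 1: $\dim Z\le d-s$.}
Choose $v_0,\dots,v_s\in\cO\otimes\cH$ such that the $u_i=y(v_i)/y(v_0)$ are
units with algebraically independent residues. Let $F$ be the closed subfield
that they generate over $\cO$. Let $M_i$ be the quotient of
$\cO_F[[K_p]][1/p]^h$ by the operators $v_j-u_jv_0$, $1\le j\le i$, and then by
its $v_0$-power torsion.

Modulo modules of smaller dimension, $M_{i-1}$ has finite length. The operator
$v_0$ is invertible on it, and $v_0^{-1}v_i$ has finitely many eigenvalues in
$F$. This set is stable under the automorphism $u_i\mapsto u_i+1$ of $F$ fixing
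the other $u_j$. It therefore omits $u_i$, and $\dim M_i\le\dim M_{i-1}-1$.
Since $M$ is a quotient of the scalar extension of $M_s$, the bound follows.

\emph{Step 2: a lower bound.}
For $\rho>\rho_0$, put
\[
M_\rho=\cD_{\rho,L^+}^h\big/\bigl(a-y(a):a\in\cH\cup\cZ\bigr).
\]
We show that the support of $\gr M_\rho$ has dimension $d'\ge d-s^+(w)$.
Suppose that $d'<d-s$.

The module $\gr M_\rho$ is spanned over $\gr L^+$ by a set of monomials
$ex^\alpha$, with $e$ a basis vector, of which $O(n^{d'})$ have degree at most
$n$. By successive approximation, every $e\beta^\alpha$ is congruent to a
series in the corresponding monomials with $\rho$-norm at most $1$. Its terms
of degree greater than $n$ have $\rho_0$-norm at most $(\rho_0/\rho)^n$. Take
$n=Cm$, with $m$ large. For each $e$ and each set $J$ of $d-s$ indices,
counting dimensions gives a relation
\begin{equation}\label{eq:relation}
\sum_\alpha c_\alpha e\beta^\alpha=\sum_i\bigl(t_i-y(t_i)\bigr)f_i+g,
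\qquad\max|c_\alpha|=1,\quad\|g\|_{\rho_0}<\rho_0^m.
\end{equation}
Here $t_i\in\cH\cup\cZ$, and $\alpha$ is supported on $J$ with $|\alpha|\le m$.
After a small perturbation, the $f_i$ are finite sums, and their coefficients
and the $c_\alpha$ lie in the fraction field $L_0$ of $y(\cA)$. The
coefficients of $g$ then lie in a finite-dimensional $\cO[1/p]$-subspace of
$L_0$. Choose an orthogonal basis of this subspace.

Let $W$ be a simple quotient of the $(\cA,Q)$-bimodule $Q_w$. The field $L_0$
acts on $W$. By Lemma \ref{lem:blocks}(2), we can renorm $W$ so that each of
the finitely many elements just chosen multiplies all norms by its absolute
value. Take the basis vector $e$ with largest image in $W$, and scale the norm
so that this image has norm $1$. In $W$, the right side of
\eqref{eq:relation} has norm less than $\rho_0^m$. Keeping the largest terms on
the left gives, for every $J$,
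\[
\sum_\alpha\bar u_{J,\alpha}\,\bar e\,x^\alpha=0
\quad\text{in}\quad\overline W=\{\|\cdot\|\le1\}/\{\|\cdot\|<1\}.
\]
The sum is nonempty, and the $u_{J,\alpha}\in L_0$ have absolute value $1$.

The $\bar u_{J,\alpha}$ are commuting automorphisms of the finite-dimensional
$\F(x)$-space $\overline W$. Pass to a residue field of the algebra that they
generate, at a point in the support of $\bar e$. Any $s+1$ of the
$u_{J,\alpha}$ satisfy a nonzero polynomial relation in the residue field of
$L^+$, and this polynomial acts nilpotently on $\overline W$. The images of the
$\bar u_{J,\alpha}$ thus generate a field of transcendence degree at most $s$.
For some $J$, the variables $x_j$, $j\in J$, are algebraically independent over
this field. This contradicts the displayed relation.

\emph{Step 3: Casimir symbols.}
Take $\rho=p^{-1/(p^n(p-1))}$ with $n$ large. The cone $Z$ is determined by the
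leading forms of finitely many relations in $M$. When $\rho$ is close to $1$,
these are also their symbols for $\|\cdot\|_\rho$. Thus $\gr M_\rho$ is
supported on $Z$. By Steps 1 and 2, its support contains a geometric component
$Z'$ of $Z$ of dimension $d-s$. This component is a cone.

The largest terms of $X_j=\log(1+\beta_j)$ have degrees $p^n$ and $p^{n+1}$,
and $\|X_j\|_\rho>1$. Let $z_i\in\cZ$ be the symmetrization of
$P_i(X_1,\dots,X_d)$. We have $|y(z_i)|\le1$. Taking the symbol of
$z_i-y(z_i)$ and extracting a $p^n$th root gives
\[
P_i(x+t_0x^{(p)})=0\quad\text{on }Z'
\]
for a constant $t_0\ne0$. Scaling $x$ gives the same equation for every $t_0$.
Lemma \ref{lem:pencil} now gives $d-s\le\nu$.
\end{proof}

\section{Hecke operators at auxiliary primes}\label{sec:aux}

We prove two estimates that are uniform in an auxiliary prime $\ell$. The first
cancels $T_\ell$ from a congruence that holds in many weights. The second
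separates the kernel of a Hecke operator from its image.

\subsection{Cancellation of $T_\ell$}

For a compactly supported continuous function $\phi:\bG(\Q_\ell)\to\Q_\ell$ and
$g\in\bG(\A_f)$, define a function on $X_\ell$ by
\[
P_g(\phi)(a)=\sum_{\gamma\in\bG(\Q)}(1_{U^\ell}\otimes\phi)(a^{-1}\gamma g).
\]
Fix an ultrametric seminorm $\|\cdot\|'$ on $C^0(X_\ell,\Q_\ell)$, bounded by
the supremum norm. Let $V$ be the $\Z_\ell$-span of finitely many monomials
prime to $\ell$. For $v\in V$, put
\[
\|v\otimes\phi\|=\sup_g\|vP_g(\phi)\|'.
\]
The same formula defines a seminorm on sums of tensors. It is invariant under
right translation of $\phi$ by all of $\bG(\Q_\ell)$, and
$\|v\otimes\phi\|\le\sup|\phi|$. For dominant $\lambda$, put
\[
\phi_{0,\lambda}=\psi_\lambda1_{U_\ell},\qquad
\phi_{1,\lambda}=\ell^{\xi(\lambda)}\psi_\lambda1_{U_\ell\tau_\ell U_\ell}.
\]
Then $P_g(\phi_{0,\lambda})\in\cP_\lambda\otimes\Q_\ell$ and
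$P_g(\phi_{1,\lambda})=\ell^{\xi(\lambda)}T_\ell P_g(\phi_{0,\lambda})$.

\begin{proposition}\label{prop:cancel}
There are constants $C_1,C_2$, depending only on $\bG$ and $\mu$, with the
following property. Let $n\ge1$, $k\ge C_2n$ and $k'\ge C_2\ell n$. Let
$F:\Z\to V$ be polynomial of degree at most $n$ on each class modulo $\ell-1$.
If
\[
\|F(\xi(\lambda))\otimes\phi_{1,\lambda}\|\le\ell^{-C_1n}
\quad\text{for all }\lambda\in\cB(k'),
\]
then $\|F(\xi(\lambda))\otimes\phi_{0,\lambda}\|\le\ell^{-n}$ for all
$\lambda\in\cB(k)$.
\end{proposition}

\begin{proof}
Write $N_0^-,T_0,N_0$ for the groups of $\Z_\ell$-points. For a character
$\chi$ of $T_0$ and $i=0,1$, let $\Psi_i(\chi)$ be supported on
$N_0^-\tau_\ell^iT_0N_0$, with value $\chi(t)$ at $n^-\tau_\ell^itn$. Since
$\mu$ is strictly dominant,
\[
\phi_{1,\omega}(g\tau_\ell g')\equiv\psi_\omega(g)\psi_\omega(g')\pmod\ell
\]
for dominant $\omega$ and $g,g'\in U_\ell$. The set $N_0^-T_0N_0$ is the locus
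in $U_\ell$ where all $\psi_\omega$ are units. Writing a fixed multiple of
$\lambda$ in terms of fundamental weights, we obtain
\begin{equation}\label{eq:bigcell}
\phi_{i,\lambda}\equiv\Psi_i(\lambda)\pmod{\ell^{k/C}}
\qquad(\lambda\in\cB(k),\ i=0,1).
\end{equation}

We next show that, for a dominant weight $s$ and a character $\chi$ of
$T(\F_\ell)$,
\begin{equation}\label{eq:invert}
\|v\otimes\Psi_0(\chi s)\|\le\ell^{C(1+|s|)}\|v\otimes\Psi_1(\chi s)\|.
\end{equation}
Let $I$ be the pro-$\ell$ Iwahori subgroup, and let $w_0$ represent the longest
Weyl element. After left translation by $w_0$, the function $\Psi_i(\chi)$ is
$\sum_t\chi(t)1_{Iw_0t\tau_\ell^iI}$. The quadratic and braid relations
\cite{Vi16} show that $1_{Iw_0\tau_\ell I}$ is invertible in the Hecke algebra
of $I$. Its inverse has coefficients in $\ell^{-C}\Z$ and is supported on
elements of bounded Cartan type. Hence
\[
\Psi_0(\chi)=\sum_gc_gR_g\Psi_1(\chi),\qquad c_g\in\ell^{-C}\Z,
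\]
where $R_g$ is right translation and the $g$ have bounded Cartan type.

The vector $g^{-1}e$ lies in $\ell^{-C|s|}$ times the Weyl lattice of $V_s$. By
interpolation in the root coordinates, $\ell^{C|s|}$ times that lattice lies in
the $\Z_\ell$-span of $(I\cap N_0^-)e$. The group $I$ fixes $\Psi_1(\chi)$, and
$\Psi_i(\chi s)=\ell^{i\xi(s)}\Psi_i(\chi)\psi_s$. Therefore
\[
\Psi_0(\chi s)=\sum_gc_gR_g\bigl(\Psi_1(\chi)\cdot R_{g^{-1}}\psi_s\bigr)
\]
is a combination of right translates of $\Psi_1(\chi s)$ with coefficients in
$\ell^{-C(1+|s|)}\Z_\ell$. This proves \eqref{eq:invert}.

Fix $\lambda\in\cB(k)$. For $z\in X^*(T)\otimes\Z_\ell$, put
\[
\chi_z(t)=\lambda(t)\,z(t^{\ell-1}),\qquad
\Phi_i(z)=F\bigl(\xi(\lambda)+(\ell-1)\xi(z)\bigr)\otimes\Psi_i(\chi_z),
\]
using the polynomial that gives $F$ on the class of $\xi(\lambda)$. Modulo
$\ell^m$, the function $\Phi_i$ is an integer-valued polynomial in $z$ of
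degree at most $m+n$. Each of its values is thus, modulo $\ell^m$, a
$\Z_\ell$-combination of its values on any \emph{grid}
$z_0+c\{0,\dots,m+n\}^{\dim T}$ with $c\in\Z_\ell^\times$.

For large $C_2$, the integral $z$ with $\lambda+(\ell-1)z\in\cB(k')$ contain a
grid for $m=C_1n$. The hypothesis and \eqref{eq:bigcell} give
$\|\Phi_1(z)\|\le\ell^{-C_1n}$ there, and hence for all $z$. Next take $m=n$
and $c=(\ell-1)^{-1}$. There is a grid on which $s=\lambda+(\ell-1)z$ is a
dominant weight with $|s|\le Cn$. On it, $\chi_z/s$ factors through
$T(\F_\ell)$. For large $C_1$, inequality \eqref{eq:invert} gives
$\|\Phi_0(z)\|\le\ell^{-n}$ on this grid, and hence at $z=0$. We conclude by
\eqref{eq:bigcell}.
\end{proof}

\subsection{Kernels and images}

We use the notation of Section \ref{sec:iwasawa} with $q=\ell$. Put
$\cC=C^0(X_\ell,\cO[1/\ell]/\cO)$ and $c=(d+2)^2$.

\begin{proposition}\label{prop:separate}
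Let $u$ have size $(L,H)$, and suppose that $\ell$ does not occur in $u$. Let
$A$ be its matrix at $\ell$, of size $r$. Let $R$ be large and
$n\ge\max(H,R^c)$. Suppose that $A$ and $A^2$ together have $\theta r$
exponents in $[R^{-c}n,R^cn]$. Then
\[
\len\bigl(\ker u\cap u\,\cC[\m^{Rn}]\bigr)\le Crn^{d+1}(R^{-1}+R^c\theta),
\]
where $C$ depends on an upper bound for $\log L/\log\ell$.
\end{proposition}

\begin{proof}
The length in question is $\len\ker u^2-\len\ker u$, computed on
$\cC[\m^{Rn}]$. This module is dual to $(\Lambda/\m^{Rn})^r$. Passing to dual
matrices preserves exponents, because $g\mapsto g^{-1}$ preserves the $\m$-adic
order. Put $m=R^{-c}n$. By \eqref{eq:upper} and \eqref{eq:free}, the length is
at most
\[
C\bigl(j_{A^2}(m)-j_A(m)+\theta r+rR^{-c}\bigr)(Rn)^{d+1}.
\]
By Lemma \ref{lem:height}(2), $\nul_n(A)=\nul_n(A^2)$. Apply Proposition
\ref{prop:null} to both matrices, with $(k,n)$ replaced by $(n,R^{d+2}n)$. We
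obtain
\[
j_{A^2}(m)-j_A(m)\le Cr\bigl(R^{-d-2}+R^{d(d+2)}(\theta+R^{-c})\bigr).
\]
Substituting proves the proposition.
\end{proof}

\section{The infinitesimal character depends on the Hecke eigenvalues}
\label{sec:trans}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:dependence}
Every block satisfies $s^+(w)=s(w)$. Consequently, $s(w)\ge b+1$.
\end{theorem}

We suppose that $s^+(w)>s(w)$ and construct too many Hecke operators that are
independent on $Q_w$.

\subsection{Independent operators}

Work in a completed algebraic closure of $L^+$, and let $\Omega$ be the
completed algebraic closure of $L_w$ in it. The character $y|_\cZ$ is the
infinitesimal character of a weight $\zeta$ with coordinates in
$\overline{L^+}$. Since $s^+(w)>s(w)$, these coordinates do not all lie in
$\Omega$. Avoiding finitely many proper subspaces, choose an admissible $\mu$
such that $\xi(\sigma\cdot\zeta)\notin\Omega$ for every Weyl element $\sigma$,
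where the dot denotes the shifted action.

If $z\notin\Omega$, then $|z-\alpha|\ge C^{-1}\max(1,|\alpha|)$ for all
$\alpha\in\Omega$. Factoring polynomials gives
\begin{equation}\label{eq:transc}
\Bigl|\sum_{i\le n}c_i\,\xi(\sigma\cdot\zeta)^i\Bigr|\ge C^{-n}\max_i|c_i|
\qquad(c_i\in L_w).
\end{equation}

For a finite set $\cV$ of monomials, let $e(\cV,X)$ be the number of elementary
divisors of $y:\cO\cV\to\cO_{L_w}$ that are not divisible by $p^X$. Modulo
$p^X$, this map factors through the image of $\cO\cV$ in
$M_h(\Lambda/\m^{2X})$. Thus
\begin{equation}\label{eq:entropy}
e(\cV,X)\le CX^d.
\end{equation}
Put $\delta=100^{-h-2}$. Choose an integer $i_0>3d/\delta$, and then
$0<\epsilon\le\delta$ with $(1+\epsilon)^{i_0}\le2$. List the auxiliary primes
in order, and divide them into $i_0$ classes according to their position
modulo $i_0$.

\begin{proposition}\label{prop:growth}
Let $\cL$ be one of these classes, let $A_0\ge1$, and let $X$ be sufficiently
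large. Let $\cV$ be a set of monomials $T_m$ with $m\le X^{A_0}$ prime to
$\cL$. Put
\[
\cV^+=\cV\cup\{vT_\ell:v\in\cV,\ \ell\in\cL,\ \ell\le X\}.
\]
Then $e(\cV^+,X^{1+\epsilon})\ge X^\delta e(\cV,X)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:dependence}]
Start with $\cV=\{1\}$ and apply Proposition \ref{prop:growth} to each class in
turn, replacing $X$ by $X^{1+\epsilon}$ each time. The final set $\cV$
satisfies $e(\cV,X^2)\ge X^{3d}$. This contradicts \eqref{eq:entropy}. The
second assertion follows from Proposition \ref{prop:degree}.
\end{proof}

\subsection{Proof of the growth estimate}

We use the box principle in the following form. If a subgroup of $\Z^n$ has
index at most $e^J$, then its elements with coordinates at most $e^H$ span a
subspace of codimension at most $J/H$. Indeed, every set of more than $J/H$
coordinates supports a nonzero such element.

Put $e_0=e(\cV,X)$, and suppose that $e(\cV^+,X^{1+\epsilon})<X^\delta e_0$.
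Fix a large constant $B_0$, to be specified in Step 5. We write $C'$ for
constants that may depend on $B_0$. All asymptotics are for $X\to\infty$.

\emph{Step 1: auxiliary operators.}
For $1\le t\le h+2$, put
\[
\eta_t=100^{-t},\qquad\cL_t=\cL\cap[X^{\eta_t/4},X^{\eta_t/2}].
\]
Let $\cV_t$ consist of $\cV$ and the products $vT_\ell$ with $v\in\cV$ and
$\ell\in\cL_1\cup\dots\cup\cL_{t-1}$. Let $I_t$ be the set of $v\in\Z\cV_t$
with coefficients at most $\exp(X^{1-\eta_t})$ and with
$|v|_w\le p^{-X^{1+\epsilon}}$. These sets increase with $t$. By the box
principle,
\begin{equation}\label{eq:codim}
\dim(\Q\cV_t/\Q I_t)\le Ce_0X^{\delta+\epsilon+\eta_t}.
\end{equation}

There are at most $X^C$ eigensystems in weights $|\lambda|\le X^2$. We can
therefore form an integral combination $u_t$ of a basis in $I_t$, with
coefficients at most $X^C$, whose kernel in these weights is the common kernel
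of $I_t$. It has size $(X^{A_0+1},2X^{1-\eta_t})$, and
$|u_t|_w\le p^{-X^{1+\epsilon}}$.

\emph{Step 2: the choice of scale.}
The matrices of the $u_t^h$ at $p$ have fewer than $(h+1)^2$ exponents in all.
Put $\epsilon_1=\epsilon/(4(h+1)^2)$. There is an interval
\[
[X_1,X_1X^{3\epsilon_1}]\subseteq[X,X^{1+\epsilon}]
\]
containing none of them. Let $j_t\in\{0,\dots,h\}$ count the exponents of
$u_t^h$ above this interval. For
$X_1X^{\epsilon_1}\le k\le C'X_1X^{2\epsilon_1}$, Proposition \ref{prop:null},
with $m=X_1$ and $n=k\log^2k$, gives
\begin{equation}\label{eq:density}
\dim\ker\bigl(u_t|\cP(k)\bigr)=\bigl(j_t/h+o(1)\bigr)\dim\cP(k).
\end{equation}
The kernels decrease with $t$, so $j_t=j_{t+1}$ for some $t\le h+1$. Fix this
$t$, and put
\[
u=u_t,\qquad u'=u_{t+1},\qquad\eta=\eta_t,\qquad j=j_t.
\]
No prime of $\cL_t$ occurs in $u$. Also $\delta,\epsilon,\eta_{t+1}\le\eta/100$.

Let $\Av$ denote the average over $\ell\in\cL_t$ with weights proportional to
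$(\log\ell)/\ell$. These weights have sum $\asymp\log X$. For a nonzero integer
$\Delta$ of $E$, the product formula gives
\begin{equation}\label{eq:product}
\Av[\ell\val_\ell\Delta]\le C\,\frac{\log|N_{E/\Q}\Delta|}{\log X}.
\end{equation}

Put $R=\log\log X$ and $n_\ell=\lceil k/\ell\rceil$. Let $\theta_\ell$ be the
number attached to $u$ and $n_\ell$ in Proposition \ref{prop:separate}. The
interval $[X_1X^{\epsilon_1},X_1X^{2\epsilon_1}]$ contains at least
$\log X/(C\log R)$ values of $k$ with successive ratios $R^{3c}$. For each
$\ell$, the corresponding $\theta_\ell$ have sum at most $2$. We may thus fix
$k$ in this interval with
\begin{equation}\label{eq:theta}
\Av[\theta_\ell]\le C\log R/\log X.
\end{equation}
Put $k'=2C_2B_0k$. We apply Section \ref{sec:aux} with $V=\Z_\ell\cV$ and with
\[
\|f\|'=\text{the distance from $f$ to }u'\cP(k')\otimes\Q_\ell
\text{ in the supremum norm}.
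\]

\emph{Step 3: $T_\ell$ is usually small on $\ker u'$.}
Let $a_0$ be an even integer nearest to $kX^{-\eta/8}$. For $a\in\Z$, let
$V'_{\ell,a}$ be the submodule of $v\in\Z_\ell\cV$ such that
\[
\|v\otimes\phi_{1,\lambda}\|\le\ell^{-a_0/2}
\quad\text{for all }\lambda\in\cB(k')\text{ with }\xi(\lambda)=a.
\]
Let $g'_{\ell,a}$ be the number of generators of $\Z_\ell\cV/V'_{\ell,a}$. We
claim that
\begin{equation}\label{eq:generators}
\Av\sum_ag'_{\ell,a}=o(e_0X).
\end{equation}

Let $Y_a$ be the kernel of $u'$ on the sum of the $\cP_\lambda$ with
$\lambda\in\cB(k')$ and $\xi(\lambda)\le a$. On $E\cV_{t+1}$, define
\[
\Theta_a(v)=\bigl(\operatorname{tr}(vT_m^*|Y_a)\bigr)_{T_m\in\cV_{t+1}}.
\]
This is a Gram matrix, so its kernel is the annihilator of $Y_a$. Its rank
$g_a$ increases with $a$. Since $I_{t+1}$ kills $Y_a$, inequality
\eqref{eq:codim} gives $g_a\le g:=Ce_0X^{3\eta/100}$.

By Lemma \ref{lem:height}, the entries of $\Theta_a$ are integers of $E$ with
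conjugates at most $X^{Ck'}$. Let $x_{\ell,a}$ count its nonzero $\ell$-adic
elementary divisors of valuation greater than $a_0/2$. Apply
\eqref{eq:product} to a nonzero minor of size $g_a$. Since
$\ell\ge X^{\eta/4}$, we obtain
\[
\Av[x_{\ell,a}]\le\frac{Cgk'}{a_0X^{\eta/4}}\le C'gX^{-\eta/8}.
\]

For $v\in\Z_\ell\cV$, the vector $\ell^{a-a_0}\Theta_{a-a_0}(vT_\ell)$ is
integral, by Lemma \ref{lem:height}(3). Pass to a submodule of $\Z_\ell\cV$
whose quotient has at most $x_{\ell,a-a_0}$ generators. We can then choose
$v'\in\Z_\ell\cV_{t+1}$, linearly in $v$, such that
$\ell^{a-a_0/2}vT_\ell-v'$ kills $Y_{a-a_0}$. After $g_a-g_{a-a_0}$ further
linear conditions on $v$, it kills $Y_a$.

By semisimplicity, this operator then maps $\cP_\lambda$ into $u'\cP_\lambda$
when $\lambda\in\cB(k')$ and $\xi(\lambda)=a$. The operator $v'$ sends the
functions $P_g(\phi_{0,\lambda})$ to functions of supremum norm at most $1$.
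Hence $v\in V'_{\ell,a}$, and
\[
g'_{\ell,a}\le x_{\ell,a-a_0}+g_a-g_{a-a_0}.
\]
Only $Ck'$ values of $a$ occur, and $\sum_a(g_a-g_{a-a_0})\le a_0g$. The left
side of \eqref{eq:generators} is therefore at most
\[
C'gkX^{-\eta/8}\le C'e_0X^{1+4\eta/100-\eta/8}.
\]
This proves the claim.

\emph{Step 4: an auxiliary polynomial in the weight.}
Let $J$ be the smallest interval of integers containing $\xi(\cB(k))$. For
$a\in J$, let $V_{\ell,a}$ be the submodule of $v\in\Z_\ell\cV$ such that
\[
\|v\otimes\phi_{0,\lambda}\|\le\ell^{-B_0n_\ell}
\quad\text{for all }\lambda\in\cB(k)\text{ with }\xi(\lambda)=a.
\]
Let $g_{\ell,a}$ be the number of generators of the quotient.

A function $J\to\Z_\ell\cV$ extends linearly to a function $\Z\to\Z_\ell\cV$
that is polynomial of degree at most $Ck/\ell\le B_0n_\ell$ on each class
modulo $\ell-1$. Moreover, $a_0/2\ge C_1B_0n_\ell$. By Proposition
\ref{prop:cancel}, if the extension takes values in the $V'_{\ell,a}$, then the
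original function takes values in the $V_{\ell,a}$. Thus
$\bigoplus_a\Z_\ell\cV/V_{\ell,a}$ is a subquotient of
$\bigoplus_a\Z_\ell\cV/V'_{\ell,a}$. It follows that
$\Av\sum_ag_{\ell,a}=o(e_0X)$.

The subgroup of $\Z\cV$ lying in $V_{\ell,a}$ for every $\ell\in\cL_t$ has
index at most $\exp(C'k\log X\cdot\Av[g_{\ell,a}])$. Let $V_a$ be the span of
its elements with coefficients at most $k^k$. The box principle gives
\[
\sum_{a\in J}\dim(\Q\cV/V_a)=o(e_0X).
\]
Choose a direct summand of $\cO\cV$ of rank $e_0$ whose primitive vectors
satisfy $|v|_w\ge p^{-X}$. Counting dimensions, we find a primitive polynomial
$F$ of degree at most $X$, with coefficients in this summand, such that
\begin{equation}\label{eq:F}
F(a)\in V_a\otimes\cO\qquad\text{for all }a\in J.
\end{equation}

\emph{Step 5: $F(\xi)$ kills most of $\ker u$.}
As in Step 1, choose $v_a\in\Z\cV$, lying in every $V_{\ell,a}$ and with
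coefficients at most $k^{2k}$, whose kernel on $\cP(k)$ is the common kernel of
$V_a$. Let $\mathbf v$ act on $\cP_\lambda$ by $v_{\xi(\lambda)}$. Put
$Y=\ker(u|\cP(k))$, and let $r_0$ be the rank of $\mathbf v$ on $Y$.

The operator $\mathbf v$ preserves $\Gamma_\ell=\Gamma_\ell(k)$. The seminorm
$\|\cdot\|'$ is invariant under right translation by $U_\ell$, so it is at most
$\ell^{-B_0n_\ell}$ on $\mathbf v\Gamma_\ell$. Let $\mathcal X_\ell$ be the
image of $\ell^{-B_0n_\ell}\mathbf v(\Gamma_\ell\cap Y_{\Q_\ell})$ in $\cC$. It
is killed by $u$ and by $\ell^{B_0n_\ell}$, and it lies in the image of
$u'\cP(k')$. We claim that
\begin{equation}\label{eq:small}
\Av[\ell\len\mathcal X_\ell]=o(k^{d+1}).
\end{equation}

By \eqref{eq:density}, the subspace $u\cP(k')$ has codimension $o(k^d)$ in
$u'\cP(k')$. By \eqref{eq:det} and \eqref{eq:product}, the average number of
nonzero elementary divisors of $u$ on $\Gamma_\ell^\circ(k')$ with valuation
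greater than $R^{1/2}n_\ell$ is also $o(k^d)$. Each direction of these two
kinds contributes $O(B_0n_\ell)$ to the length. After discarding them, we are
left with elements $uf$, where $f\in\cC$ is represented by a function in
$\cP(k')\otimes\Q_\ell$ of supremum norm at most $\ell^{(B_0+R^{1/2})n_\ell}$.

By the second inequality of Lemma \ref{lem:norms}, such an $f$ is killed by
$\m^{Rn_\ell}$. Proposition \ref{prop:separate} applies to $u$, since
$2X^{1-\eta}\le n_\ell$. As $|\cG(\F_\ell)|\,n_\ell^d\le Ck^d$, it bounds the
remaining length by $Cn_\ell k^d(R^{-1}+R^c\theta_\ell)$. Now \eqref{eq:theta}
gives \eqref{eq:small}.

The nonzero elementary divisors of $\mathbf v$, from
$\Gamma_\ell\cap Y_{\Q_\ell}$ to $\Gamma^\circ_\ell(k)\cap Y_{\Q_\ell}$, have
total valuation at least $r_0B_0n_\ell-\len\mathcal X_\ell$. Changing the
target lattice and using \eqref{eq:det}, we get
\[
\val_\ell\det{}'(\mathbf v|Y)\ge r_0B_0n_\ell-\len\mathcal X_\ell
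-\len\bigl(\Gamma^\circ_\ell(k)/\Gamma_\ell\bigr).
\]
The determinant is a nonzero integer of $E$ with norm at most
$\exp(Ck^{d+1}\log X)$. Multiply by $\ell$ and average. Lemma
\ref{lem:translates}, \eqref{eq:product} and \eqref{eq:small} give
\[
r_0B_0k\le(C+o(1))k^{d+1},
\]
where $C$ does not depend on $B_0$. We choose $B_0$ so large that
$r_0\le\dim\cP(k)/(2h)$.

\emph{Step 6: the contradiction.}
By the Harish-Chandra isomorphism, there is an element of
$\cO[1/p]\otimes\cH\otimes\cZ$ that acts on each $S_\lambda$ by
$\prod_\sigma F(\xi(\sigma\cdot\lambda))$. Multiplying it by $p^{CX}$ gives an
element $F^*$ that is a polynomial of degree $O(X)$ in the $X_i$, with
coefficients in $\cO\otimes\cH$. By \eqref{eq:transc},
\begin{equation}\label{eq:large}
\|F^*\|\le1,\qquad|F^*|_w\ge p^{-CX}.
\end{equation}
By \eqref{eq:F}, it kills $Y\cap\ker\mathbf v$. Step 5 and \eqref{eq:density}
show that the block matrix $(u^h\ \,F^*)$ has corank at least
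\begin{equation}\label{eq:corank}
\bigl(j-\tfrac12-o(1)\bigr)\rk\cW(k)
\end{equation}
on $\cW(k)[1/p]$.

Since $\|X_i\|_\rho\le C/(1-\rho)$, the coefficient of $\beta^\alpha$ in $F^*$
has absolute value at most $(2+|\alpha|)^{CX}$. Multiply $F^*$ by
$p^{CX\log X}$ and truncate in degree $Ck$, with large constants. We obtain
$F'\in M_h(\Lambda)$. It agrees with that multiple of $F^*$ modulo $\pi^k$,
both over $Q^\circ$ and, by \eqref{eq:W}, on $\cW(k)^h$.

The column span of $u^h$ over $Q^\circ$ contains $\pi^{X_1}S$, for a direct
summand $S$ of rank $h-j$. By Lemma \ref{lem:blocks}(1), $u^h$ has norm at most
$p^{-X^{1+\epsilon}}$ on $Q_w$. The projection of $S$ to $Q_w$ therefore has
norm $o(1)$. Unit vectors of $Q_w$ thus have distance at least $1/C$ from
$S\otimes Q$. By \eqref{eq:large} and Lemma \ref{lem:blocks}(1), $F'$ sends
such a vector to a vector at distance at least $p^{-CX\log X}$ from
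$S\otimes Q$. It follows that
\[
j_{(u^h\ F')}(m)\le j-1\qquad\text{for }m=C(X_1+X\log X)=o(k).
\]
Apply \eqref{eq:upper} to $P=\cW(k)/\pi^k$. The corank of $(u^h\ \,F^*)$ is at
most $(j-1+o(1))\rk\cW(k)$. This contradicts \eqref{eq:corank} and proves
Proposition \ref{prop:growth}.\qed

\section{Dimension and multiplicities}\label{sec:main}

We return to the semisimple group $G$, with $U_p=K_p$. Lemmas
\ref{lem:norms}, \ref{lem:length} and \ref{lem:blocks} hold for $G$ with the
same proofs. From now on, $\cH,\T,\Lambda,D,Q$ and $h$ refer to $G$. We
identify $\T$ with the closure of $\Z_p\otimes\cH$ in $M_h(\Lambda)$.

\subsection{Hecke operators independent on every block}

\begin{proposition}\label{prop:coordinates}
There are $v_0,\dots,v_b\in\cO\otimes\cH$ such that
\[
|P(v_0,\dots,v_b)|_w=|v_0|_w^m\ne0
\]
for every block $w$ and every primitive homogeneous polynomial $P$ over $\cO$
of degree $m$.
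\end{proposition}

\begin{proof}
The completed homology of $\bG$ is
$\widetilde H\,\widehat\otimes\,\Z_p[[\Z_p^\times/\pm1]]$. Consider its summand
with trivial Teichm\"uller character. Given a block $w$ for $G$, choose a block
$w'$ for $\bG$ meeting the scalar extension of $Q_w$ in this summand. Then
$L_{w'}$ is topologically generated over $L_w$ by one element, namely a
generator of $1+p\Z_p$. Theorem \ref{thm:dependence} gives
$s(w)\ge s(w')-1\ge b$.

By weak approximation for the finitely many seminorms on $\cO[1/p]\otimes\cH$,
we can find $b$ fractions $v_i/v_0$ that are units with algebraically
independent residues in every $L_w$.
\end{proof}

\subsection{The Krull dimension}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may replace $\T$ by its finite flat extension $\cO\otimes\T$. An element on
which all the $|\cdot|_w$ vanish is nilpotent. Hence the minimal prime
$\mathfrak p$ is the kernel of some $|\cdot|_w$. It kills a simple quotient of
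$Q_w$, so $D^h/\mathfrak pD^h$ has dimension $h'\ge1$ over $D$.

By Lemma \ref{lem:blocks}, $v_0$ is invertible on this space, and the
$u_i=v_i/v_0$ are power-bounded. Choose a basis in which the $u_i$ are
integral. By Proposition \ref{prop:coordinates}, every primitive polynomial in
the $u_i$ is invertible modulo $\pi$.

Let $\Lambda^\circ=\Lambda[1/p]\cap Q^\circ$, so that
$\Lambda^\circ/\pi=\F[x]$. If $f\in\Lambda^\circ$ has nonzero reduction, its
powers form an Ore set modulo each $\pi^n$. The completed localization
$R_f\subseteq Q^\circ$ satisfies $R_f/\pi=\F[x,1/\bar f]$. Choose $f$ to clear
the denominators of $v_0^{-1}$, of the $u_i$, of the projection
$D^h\to D^{h'}$, and of a section of it. Then the $u_i$ preserve $R_f^{h'}$,
and $\T/\mathfrak p$ acts on $R_f^{h'}[1/p]$.

The module $R_f^{h'}/\pi$ is torsion-free over the polynomial ring
$\F[u_1,\dots,u_b]$, and it is finite over a finitely generated algebra over
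this ring. By generic freeness, it becomes free after inverting a nonzero
polynomial $\bar g$. Choose a maximal ideal not containing $\bar g$, generated
by a regular sequence $\bar g_1,\dots,\bar g_b$. Lift these polynomials to
$\cO$, and let $M$ be the $\pi$-adic completion of $R_f^{h'}[1/g(u)]$.

Inductively, $g_i(u)$ is injective on $M/(g_1(u),\dots,g_{i-1}(u))$, with
nonzero, complete, $\pi$-torsion-free cokernel. The elements
$v_0^{\deg g_i}g_i(u)\in\T$ therefore form a regular sequence on the
$(\T/\mathfrak p)[1/p]$-module $M[1/p]$, with nonzero quotient.

In any commutative ring, a nonzerodivisor on a faithful module lies in no
minimal prime. Applying this $b$ times gives $\dim(\T/\mathfrak p)[1/p]\ge b$.
Every maximal ideal of $\T$ contains $p$, so $\dim\T/\mathfrak p\ge b+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
The first assertion is immediate. Under the cotangent bound, compactness gives
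a surjection $W(A_\m/\n)[[X_1,\dots,X_b]]\to A_\m$. Its source is a domain of
dimension $b+1$, so its kernel is zero.
\end{proof}

\subsection{Multiplicities of classical eigensystems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose a large prime $p$ with $U_p=\cG(\Z_p)$. Adding $p$ to $\mathcal R$ and
replacing $U_p$ by $K_p$ can only increase the sum to be bounded. Let $\Sigma$
be the set of eigensystems with $m_k(c)\ge M$. We may assume that it is
nonempty. It is stable under $\mathrm{Gal}(\overline\Q/E)$ and has at most
$Ck^b/M$ elements. Hence there is a primitive homogeneous polynomial $P$, of
degree $1\le m\le CkM^{-1/b}$, such that $v=P(v_0,\dots,v_b)$ vanishes on
$\Sigma$.

By Proposition \ref{prop:coordinates} and Lemma \ref{lem:blocks}(1), all
exponents of $v$ are at most $Cm$. Let $\cW$ be the image of $\Lambda$ in
$\bigoplus_{|\lambda|\le k}\End V_\lambda$. It satisfies \eqref{eq:W}.
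Applying \eqref{eq:upper} to $\cW/\pi^k$ gives
\[
\sum_{c\in\Sigma}\sum_{|\lambda|\le k}\dim S_\lambda[c]\cdot\dim V_\lambda
\le Cmk^{\dim G-1}\le CM^{-1/b}k^{b+\nu}.
\]
Put $\theta=M^{-1/(2b)}$. The weights with $\dim V_\lambda\ge\theta k^\nu$ thus
contribute at most $C\theta k^b$ to $\sum_{c\in\Sigma}m_k(c)$. There are
$O(k^{b-\nu})$ weights in all, and $\dim S_\lambda\le h\dim V_\lambda$. The
remaining weights therefore contribute at most $C\theta k^b$ as well.
\end{proof}

\end{document}
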